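\documentclass[10pt,reqno]{amsart}

\usepackage{a4wide}
\usepackage{amssymb}
\usepackage{upgreek}
\usepackage{dsfont}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\newcommand{\cst}{\ensuremath{\mathrm{C}^*}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\I}{\mathds{1}}
\newcommand{\tens}{\otimes}
\newcommand{\vtens}{\mathbin{\overline{\otimes}}}
\newcommand{\hh}[1]{\widehat{#1}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\is}[2]{\left\langle{#1}\,\middle|\,{#2}\right\rangle}
\newcommand{\kb}[1]{|{#1}\rangle\langle{#1}|}

\newcommand{\GG}{\mathbb{G}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bh}{\boldsymbol{h}}
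\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sH}{\mathsf{H}}

\DeclareMathOperator{\C}{C}
\DeclareMathOperator{\B}{B}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Ltwo}{\mathnormal{L}_2}
\DeclareMathOperator{\Linf}{\mathnormal{L}_\infty}
\DeclareMathOperator{\HS}{HS}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[The von Neumann algebra of a $\mathrm{C}^*$-simple quantum group]{The von Neumann algebra of a $\mathrm{C}^*$-simple discrete quantum group is a factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $L_\infty(\mathbb{G})$ is a factor for every compact quantum group $\mathbb{G}$ whose reduced $\mathrm{C}^*$-algebra is simple and, more generally, whenever the dual of $\mathbb{G}$ has trivial amenable radical. We also determine the type of this factor. If $\mathbb{G}$ is not of Kac type then it is of type $\mathrm{III}_\lambda$ for an explicit $\lambda\in\left]0,1\right]$. The proof combines trace class densities of the Haar measure, produced by a random walk, with an operator implementing the scaling group.
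\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Murray and von Neumann, the center of the von Neumann algebra of a discrete group $\Gamma$ is supported on the finite conjugacy classes of $\Gamma$. The union of these classes is an amenable normal subgroup. Hence the algebra is a factor as soon as the amenable radical of $\Gamma$ is trivial, and in particular when the reduced \cst-algebra of $\Gamma$ is simple.

For a compact quantum group $\GG$ there are no conjugacy classes to count, and it is much harder to decide whether $\Linf(\GG)$ is a factor. In the Kac case central projections give rise to traces. The results of \cite{KKSV,ASK}, which extend the unique trace theorem of \cite{BKKO}, then show that simplicity of the reduced \cst-algebra $\C(\GG)$ implies factoriality. Outside the Kac case central projections only give KMS states, and factoriality has been obtained from stronger information. It was established, together with the type, for a range of free orthogonal quantum groups in \cite{VV} and for the free unitary quantum groups in the appendix to \cite{DFY}. It also follows from the quantum Powers averaging property of \cite{ASV}, which implies both simplicity and uniqueness of the KMS state. To our knowledge it has been open whether simplicity alone suffices, and which types are then possible. The second question has no classical counterpart. Factors of type $\mathrm{II}_\infty$ and of all types $\mathrm{III}_\lambda$, including $\mathrm{III}_0$, do arise from compact quantum groups (\cite{KW,factors}).

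In this paper we answer both questions. We only assume that the dual $\hh{\GG}$ has \emph{trivial amenable radical} (Subsection \ref{radical}), which is automatic if $\C(\GG)$ is simple. We show that $\Linf(\GG)$ is then a factor (Theorem \ref{factor}). If $\GG$ is not of Kac type, the eigenvalues of its $\uprho$-operators generate either a dense subgroup of $\left]0,+\infty\right[$ or a group $q^{\ZZ}$ with $0<q<1$. In the first case the factor is of type $\mathrm{III}_1$. In the second it is of type $\mathrm{III}_q$ or $\mathrm{III}_{q^2}$, and an algebraic condition decides which (Theorem \ref{type}). Our results concern normal states only, and we do not settle whether simplicity implies that the Haar measure is the only KMS state on $\C(\GG)$.

The method shares some features with the proof by Krajczok and So{\l}tan that the quantum disk is not a quantum group (\cite{disk}). They represent the Haar measure by a trace class density, implement the scaling group by an operator $B$, and exploit the way matrix elements shift the eigenspaces of these operators. There the density exists because the algebra is of type $\mathrm{I}$. We use instead densities $D$ on $\Ltwo(\GG)$, which exist for every $\GG$. A random walk (Sections \ref{walk} and \ref{harmonic}) yields such densities which asymptotically commute with a given central element. From them we construct in Section \ref{DB} a representation of $\C(\GG)$ and an operator $B$ implementing the scaling group in it. The shift of eigenspaces then describes the center of $\Linf(\GG)$ and that of its continuous core.

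Several ingredients are borrowed. The invariance formula \eqref{stat} appears in \cite{VV} and has recently been used in \cite{scaling} to study inner scaling groups. Harmonic operators come from the theory of non-commutative Poisson boundaries (\cite{Izumi}), and the Markov operator of Section \ref{harmonic} is a non-tracial version of those in \cite{DasPeterson}. Lemma \ref{recurrence} is an instance of Atkinson's recurrence theorem (\cite{Atkinson}). We include proofs of what we need from these sources.

Our conventions for compact quantum groups are those of \cite{NTbook}. The Haar measure of $\GG$ is denoted by $\bh$ and its GNS vector by $\Omega\in\Ltwo(\GG)$. The algebras $\C(\GG)$ and $M=\Linf(\GG)$ are the norm closure and the weak closure of $\Pol(\GG)$ in $\B(\Ltwo(\GG))$. We write $(\sigma_t)_{t\in\RR}$ for the modular group of $\bh$, $\nabla$ for the modular operator, $M^\sigma$ for the centralizer and $(\tau_t)_{t\in\RR}$ for the scaling group. Scalar products are linear in the second variable. Representations of \cst-algebras are unital and act on non-zero spaces. No separability is assumed.

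\section{First observations}\label{first}

\subsection{Matrix elements}

For $\alpha\in\Irr(\GG)$ we choose a unitary representation $U^\alpha\in\alpha$ and an orthonormal basis in which $\uprho_\alpha$ is diagonal with entries $\uprho_{\alpha,i}$. We put $d_\alpha=\Tr\uprho_\alpha=\Tr\uprho_\alpha^{-1}$ and $\chi_\alpha=\sum_iU^\alpha_{i,i}$. The following facts can be found in \cite[Sections 1.4 and 1.7]{NTbook}. The vectors
\begin{equation}\label{onb}
(d_\alpha\uprho_{\alpha,i})^{1/2}\,U^\alpha_{i,j}\Omega
\end{equation}
form an orthonormal basis of $\Ltwo(\GG)$, and
\[
\sigma_t(U^\alpha_{i,j})=(\uprho_{\alpha,i}\uprho_{\alpha,j})^{\ii t}U^\alpha_{i,j},\qquad
\tau_t(U^\alpha_{i,j})=(\uprho_{\alpha,i}/\uprho_{\alpha,j})^{\ii t}U^\alpha_{i,j}.
\]
In particular the KMS condition gives
\begin{equation}\label{kms}
\bh\bigl(a\,{U^\alpha_{i,j}}^*\bigr)=\uprho_{\alpha,i}\uprho_{\alpha,j}\,\bh\bigl({U^\alpha_{i,j}}^*a\bigr),\qquad a\in M.
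\end{equation}
The $\uprho$-operators are compatible with direct sums, tensor products and unitary equivalence. The matrix $\overline{U^\alpha}$ with entries $(\uprho_{\alpha,i}/\uprho_{\alpha,j})^{1/2}{U^\alpha_{i,j}}^*$ is an irreducible unitary representation whose $\uprho$-operator has entries $\uprho_{\alpha,i}^{-1}$. Its class is denoted by $\bar\alpha$.

From \eqref{kms} and the unitarity of $U^\alpha$ we get, for each $i$ and all $a\in M$,
\begin{equation}\label{stati}
\sum_j\uprho_{\alpha,j}\,\bh\bigl({U^\alpha_{i,j}}^*a\,U^\alpha_{i,j}\bigr)=\uprho_{\alpha,i}^{-1}\,\bh(a),
\end{equation}
and therefore
\begin{equation}\label{stat}
\frac{1}{d_\alpha}\sum_{i,j}\uprho_{\alpha,j}\,\bh\bigl({U^\alpha_{i,j}}^*a\,U^\alpha_{i,j}\bigr)=\bh(a).
\end{equation}

\subsection{The amenable radical}\label{radical}

We say that $\hh{\GG}$ has \emph{trivial amenable radical} if no representation of the reduced algebra $\C(\GG)$ annihilates a non-zero Hopf $*$-ideal of $\Pol(\GG)$. In other words, no such representation factors through a proper closed quantum subgroup of $\GG$. If $\hh{\GG}$ is a discrete group $\Gamma$ then Hopf $*$-ideals correspond to normal subgroups. A normal subgroup acts trivially in some representation of the reduced \cst-algebra of $\Gamma$ if and only if it is amenable, so we recover the usual notion.

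If $\C(\GG)$ is simple then all its representations are faithful, and hence $\hh{\GG}$ has trivial amenable radical. The condition will be used only through the next lemma.

\begin{lemma}\label{inner}
Assume that $\hh{\GG}$ has trivial amenable radical. Let $\pi$ be a representation of $\C(\GG)$ and let $U$ be a unitary representation of $\GG$ on a finite-dimensional space $\sH$. If $T\in\B(\sH)$ is self-adjoint and $T\tens\I$ commutes with $(\id\tens\pi)U$ then $T\tens\I$ commutes with $U$. In particular $\pi$ is injective on the set of one-dimensional representations $g\in\Pol(\GG)$.
\end{lemma}

\begin{proof}
The commutator $C=[T\tens\I,U]$ satisfies
\[
(\id\tens\Delta)C=C_{12}U_{13}+U_{12}C_{13},\qquad(\id\tens\epsilon)C=0,\qquad(\id\tens S)C=-C^*=-U^*CU^*,
\]
where $\epsilon$ is the counit and $S$ the antipode. Thus the entries of $C$ generate a Hopf $*$-ideal. It is annihilated by $\pi$, so $C=0$. For the last claim take $U=g\oplus g'$ and let $T$ be the flip.
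\end{proof}

\subsection{Central families}\label{families}

An element $a\in\Pol(\GG)$ has \emph{degree} $r\in\RR$ if $\sigma_t(a)=\ee^{\ii rt}a$ for all $t$. By a \emph{central family} we mean a bounded, norm continuous function $z\colon\RR\to M^\sigma$ such that
\begin{equation}\label{central}
z(s)\,a=a\,z(s+r)
\end{equation}
for all $s,r\in\RR$ and all $a\in\Pol(\GG)$ of degree $r$. Applying \eqref{central} to $a^*$ shows that $s\mapsto z(s)^*$ is again a central family. Every element of the center of $M$ defines a constant central family.

Further examples come from the continuous core $M\rtimes_\sigma\RR$. Let $V_r$ be the unitary on $\Ltwo(\RR)$ given by $(V_rf)(s)=f(s+r)$. After a Fourier transform, the core is the subalgebra of $M\vtens\B(\Ltwo(\RR))$ generated by $\I\tens\Linf(\RR)$ and the operators $a\tens V_r$ with $a\in\Pol(\GG)$ of degree $r$. The dual action is given by translations.

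\begin{lemma}\label{core}
The center of $M\rtimes_\sigma\RR$ has a $\sigma$-weakly dense subspace consisting of central families.
\end{lemma}

\begin{proof}
A central element commutes with $\I\tens\Linf(\RR)$, so it lies in $M\vtens\Linf(\RR)$. Averaging central elements over the dual action against functions from $\C_c(\RR)$ gives a $\sigma$-weakly dense subspace of the center consisting of bounded, norm continuous functions $z\colon\RR\to M$. Commutation of such a $z$ with $a\tens V_r$ is exactly \eqref{central}. All generators of the core commute with the unitary function $s\mapsto\ee^{\ii st}\nabla^{\ii t}$, so $z(s)\in M^\sigma$ for all $s$.
\end{proof}

From now until the end of Section \ref{DB} the quantum group $\GG$ is arbitrary and $z$ is a fixed central family.

\section{A random walk on matrix elements}\label{walk}

The range of $z$ is separable. Hence there is a non-empty countable set $\Sigma\subset\Irr(\GG)$, closed under conjugation, such that all vectors $z(s)\Omega$ lie in the closed span of the vectors \eqref{onb} with $\alpha\in\Sigma$. Choose a probability measure $\mu$ with support $\Sigma$ such that
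\[
\mu(\bar\alpha)=\mu(\alpha)\quad\text{for all }\alpha,\qquad\sum_\alpha\mu(\alpha)\|\log\uprho_\alpha\|<+\infty.
\]
Let $X$ be the set of triples $x=(\alpha,i,j)$ labeling the matrix elements with $\alpha\in\Sigma$, and put
\[
y_x=\Bigl(\frac{\mu(\alpha)\uprho_{\alpha,j}}{d_\alpha}\Bigr)^{1/2}U^\alpha_{i,j},\qquad
\ell_x=\log(\uprho_{\alpha,i}\uprho_{\alpha,j}).
\]
For a word $w=x_1\dotsm x_n$ of length $|w|=n\geq0$ let $y_w=y_{x_1}\dotsm y_{x_n}$ and $\ell_w=\ell_{x_1}+\dotsb+\ell_{x_n}$, so that $y_w$ has degree $\ell_w$. By unitarity and \eqref{stat}
\begin{equation}\label{kraus}
\sum_{x\in X}y_x^*y_x=\I,\qquad\sum_{x\in X}\bh(y_x^*ay_x)=\bh(a),\qquad a\in M.
\end{equation}
The numbers $\PP(w)=\|y_w\Omega\|^2$ therefore satisfy $\sum_x\PP(xw)=\PP(w)=\sum_x\PP(wx)$. They are the cylinder probabilities of a shift invariant probability measure $\PP$ on $X^{\ZZ}$.

Let $I\subset\RR$ be a closed interval of length one. For $s\in I$ and $k\geq1$ let $\cS_k(s)$ be the set of words $w=x_1\dotsm x_n$ such that $s+\ell_w\in I$ and exactly $k$ indices $m\in\{1,\dotsc,n\}$ satisfy $s+\ell_{x_1\dotsm x_m}\in I$. These words describe the walk started at $s$ and stopped at its $k$-th return to $I$. They have length at least $k$, and none of them is a proper initial segment of another.

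\begin{lemma}\label{recurrence}
For almost every $s\in I$ and every $k$ we have $\sum_{w\in\cS_k(s)}\PP(w)=1$.
\end{lemma}

\begin{proof}
Write $\omega\in X^{\ZZ}$ as $\omega_m=(\alpha_m,i_m,j_m)$. Sum $y_w^*y_w$ successively over $i_1,i_2,\dotsc,i_n$. By unitarity we find that the pairs $(\alpha_m,j_m)$ are independent with common law $\mu(\alpha)\uprho_{\alpha,j}/d_\alpha$. Next sum $\bh(y_w^*y_w)$ successively over $j_n,j_{n-1},\dotsc,j_1$. By \eqref{stati} the pairs $(\alpha_m,i_m)$ are independent with common law $\mu(\alpha)\uprho_{\alpha,i}^{-1}/d_\alpha$. The variables $\log\uprho_{\alpha_m,j_m}$ and $\log\uprho_{\alpha_m,i_m}$ are integrable, and their means are opposite because $\mu(\bar\alpha)=\mu(\alpha)$. The strong law of large numbers, applied to each of the two sequences, gives
\begin{equation}\label{lln}
\tfrac1n\,\ell_{\omega_1\dotsm\omega_n}\longrightarrow0\qquad\text{for $\PP$-almost every }\omega.
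\end{equation}

Let $\Theta$ be the transformation of $X^{\ZZ}\times\RR$ which shifts $\omega$ and replaces $s$ by $s+\ell_{\omega_1}$. It is invertible and preserves the product of $\PP$ and the Lebesgue measure. Let $N$ be the set of points of $X^{\ZZ}\times I$ which never return to $X^{\ZZ}\times I$. The sets $\Theta^n(N)$ are pairwise disjoint.

Suppose that $N$ is not null. By Egorov's theorem it has a subset $N'$ of measure $c>0$ on which \eqref{lln} is uniform. Given $\varepsilon>0$, for large $m$ the sets $\Theta^n(N')$ with $m\leq n<2m$ all lie in the product of $X^{\ZZ}$ and one interval of length $1+4\varepsilon m$. Then $mc\leq1+4\varepsilon m$ for large $m$, which is false if $4\varepsilon<c$. Thus $N$ is null. A point of $X^{\ZZ}\times I$ which returns only finitely many times belongs to $\bigcup_{n\geq0}\Theta^{-n}(N)$, and the lemma follows from Fubini's theorem.
\end{proof}

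\begin{lemma}\label{reverse}
For any continuous function $\zeta\colon I\to\Ltwo(\GG)$ and any $k$ we have
\[
\int_I\sum_{w\in\cS_k(s)}\bigl\|y_w\,\zeta(s+\ell_w)\bigr\|^2\,ds\leq\int_I\|\zeta(s)\|^2\,ds.
\]
\end{lemma}

\begin{proof}
For $s'\in I$ let $\cS'(s')$ be the set of words $w$ with $s'-\ell_w\in I$ and $w\in\cS_k(s'-\ell_w)$. Substituting $s'=s+\ell_w$ separately for each $w$ turns the left hand side into
\[
\int_I\sum_{w\in\cS'(s')}\|y_w\zeta(s')\|^2\,ds'.
\]
It remains to show that $\sum_{w\in\cS'(s')}y_w^*y_w\leq\I$.

A word in $\cS'(s')$ describes a path which starts in $I$, ends at $s'$ and visits $I$ exactly $k+1$ times, counting both ends. Hence no word in $\cS'(s')$ is a proper final segment of another. It follows that for fixed $n$ the words $vw$ of length $n$ with $w\in\cS'(s')$ are all distinct, and \eqref{kraus} gives
\[
\sum_{\substack{w\in\cS'(s')\\|w|\leq n}}y_w^*y_w
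=\sum_{\substack{w\in\cS'(s')\\|w|\leq n}}\;\sum_{|v|=n-|w|}y_{vw}^*y_{vw}
\leq\sum_{|u|=n}y_u^*y_u=\I.\qedhere
\]
\end{proof}

\section{Harmonic operators}\label{harmonic}

By \eqref{kraus} the formula $R_x\,a\Omega=ay_x\Omega$ ($a\in M$) defines operators $R_x\in M'$ with $\sum_xR_x^*R_x=\I$. We obtain a normal unital completely positive map
\[
\cP(T)=\sum_{x\in X}R_x^*TR_x,\qquad T\in\B(\Ltwo(\GG)),
\]
which is an $M$-bimodule map. We call $T$ \emph{harmonic} if $\cP(T)=T$. For $b\in M^\sigma$ we write $R(b)$ for the bounded operator $a\Omega\mapsto ab\Omega$, and we note that $R(b)^*=R(b^*)$.

\begin{lemma}\label{energy}
Let $T$ be harmonic.
\begin{enumerate}
\item\label{en1} The numbers $E(w)=\sum_{x\in X}\bigl\|[T,R_x]y_w\Omega\bigr\|^2$ satisfy $\sum_wE(w)\leq\|T\|^2$, where the sum runs over all words.
\item\label{en2} If $\sum_{w\in\cS_k(s)}\PP(w)=1$ then $\is{\Omega}{T\Omega}=\sum_{w\in\cS_k(s)}\is{y_w\Omega}{Ty_w\Omega}$.
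\end{enumerate}
\end{lemma}

\begin{proof}
Expanding the commutators gives $\sum_x[T,R_x]^*[T,R_x]=\cP(T^*T)-T^*T$. Therefore
\[
\sum_{|w|=n}E(w)=\is{\Omega}{\cP^{n+1}(T^*T)\Omega}-\is{\Omega}{\cP^{n}(T^*T)\Omega},
\]
and \eqref{en1} follows by summing over $n$.

For any word $w$ we have $\is{y_w\Omega}{Ty_w\Omega}=\sum_x\is{y_{wx}\Omega}{Ty_{wx}\Omega}$. Start from the empty word and apply this identity $n$ times, leaving untouched the terms indexed by $\cS_k(s)$. Doing the same with $\I$ in place of $T$ bounds the remaining terms, and we get
\[
\Bigl|\is{\Omega}{T\Omega}-\sum_{\substack{w\in\cS_k(s)\\|w|\leq n}}\is{y_w\Omega}{Ty_w\Omega}\Bigr|
\leq\|T\|\Bigl(1-\sum_{\substack{w\in\cS_k(s)\\|w|\leq n}}\PP(w)\Bigr).
\]
Letting $n\to\infty$ proves \eqref{en2}.
\end{proof}

\begin{proposition}\label{commute}
For every harmonic operator $T$ and every $s\in\RR$ we have $\is{\Omega}{[T,z(s)]\Omega}=0$.
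\end{proposition}

\begin{proof}
The function $F(s)=\is{\Omega}{[T,z(s)]\Omega}$ is continuous, so it is enough to show that $\int_I|F(s)|\,ds=0$ for every closed interval $I$ of length one. By \eqref{central}, applied to $z$ and to its adjoint,
\[
z(s)y_w\Omega=R\bigl(z(s+\ell_w)\bigr)y_w\Omega,\qquad z(s)^*y_w\Omega=R\bigl(z(s+\ell_w)\bigr)^*y_w\Omega.
\]
The operator $[T,z(s)]$ is harmonic. Hence Lemmas \ref{recurrence} and \ref{energy}\eqref{en2} show that
\begin{equation}\label{Fsum}
F(s)=\sum_{w\in\cS_k(s)}\is{y_w\Omega}{\bigl[T,R\bigl(z(s+\ell_w)\bigr)\bigr]y_w\Omega}
\end{equation}
for all $k$ and almost all $s\in I$.

Fix $\varepsilon>0$. For a finite set $\Sigma_0\subset\Sigma$ let $p(s)\in\Pol(\GG)$ be obtained by keeping the terms with $\alpha\in\Sigma_0$ in the expansion of $z(s)\Omega$ in the basis \eqref{onb}. Put $e(s)=z(s)-p(s)$. The basis consists of eigenvectors of $\nabla$, so $p(s)$ and $e(s)$ belong to $M^\sigma$, on which $\bh$ is a trace. By Dini's theorem we can choose $\Sigma_0$ so that
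\[
\|e(s)^*\Omega\|=\|e(s)\Omega\|\leq\varepsilon,\qquad s\in I.
\]
Moreover $R(p(s))=\sum_xc_x(s)R_x$ for finitely many continuous functions $c_x$. Let $C$ be a constant with $\sum_x|c_x(s)|^2\leq C^2$ for $s\in I$. It does not depend on $k$.

With $s'=s+\ell_w\in I$, the absolute value of the term of \eqref{Fsum} indexed by $w$ is at most
\[
\PP(w)^{1/2}\Bigl(C\,E(w)^{1/2}+\|T\|\,\|y_we(s')\Omega\|+\|T\|\,\|y_we(s')^*\Omega\|\Bigr).
\]
We sum over $w\in\cS_k(s)$, integrate over $I$, and use the Cauchy--Schwarz inequality and Lemma \ref{reverse}. Since the words in $\cS_k(s)$ have length at least $k$, the result is
\[
\int_I|F(s)|\,ds\leq C\Bigl(\sum_{|w|\geq k}E(w)\Bigr)^{1/2}+2\|T\|\varepsilon.
\]
By Lemma \ref{energy}\eqref{en1} the first term tends to zero as $k\to\infty$. As $\varepsilon$ was arbitrary, the integral vanishes.
\end{proof}

\section{The densities $D_\nu$ and the operator $B$}\label{DB}

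For a probability measure $\nu$ on $\Irr(\GG)$ put
\[
D_\nu=\sum_{\alpha}\frac{\nu(\alpha)}{d_\alpha}\sum_{i,j}\uprho_{\alpha,j}\,\kb{U^\alpha_{i,j}\Omega},\qquad
\xi_\nu=\sum_\alpha\nu(\alpha)^{1/2}\chi_\alpha\Omega.
\]
The vectors $\chi_\alpha\Omega$ are orthonormal, so $\|\xi_\nu\|=1$. By \eqref{stat} the positive operator $D_\nu$ is a trace class density of the Haar measure, i.e.~$\Tr(D_\nu a)=\bh(a)$ for $a\in M$. It is diagonal in the basis \eqref{onb}:
\begin{equation}\label{eigen}
D_\nu\,U^\alpha_{i,j}\Omega=\frac{\nu(\alpha)}{d_\alpha^2}\,\frac{\uprho_{\alpha,j}}{\uprho_{\alpha,i}}\,U^\alpha_{i,j}\Omega.
\end{equation}

\begin{proposition}\label{almost}
There are probability measures $\nu_n$ on $\Irr(\GG)$ such that $\bigl\|[z(s),D_{\nu_n}^{1/2}]\bigr\|_{\HS}\to0$ for every $s\in\RR$.
\end{proposition}

\begin{proof}
The pre-adjoint of $\cP$ is the contraction $\cP_*(D)=\sum_xR_xDR_x^*$ of the space of trace class operators, whose norm we denote by $\|\cdot\|_1$. Proposition \ref{commute} says that the trace class operator $[z(s),\kb{\Omega}]$ annihilates the kernel of $\id-\cP$. By the Hahn--Banach theorem it lies in the norm closure of the range of $\id-\cP_*$. On this closure the means $\frac1n\sum_{k=1}^n\cP_*^k$ tend pointwise to zero. Since $\cP_*$ is an $M$-bimodule map, we obtain
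\[
\bigl\|[z(s),D_n]\bigr\|_1\longrightarrow0,\qquad\text{where}\quad
D_n=\frac1n\sum_{k=1}^n\cP_*^k\bigl(\kb{\Omega}\bigr)=\frac1n\sum_{k=1}^n\sum_{|w|=k}\kb{y_w\Omega}.
\]

Let us check that $D_n$ has the required form. For a finite-dimensional unitary representation $U$ let $b_{i,j}$ be the entries of $U(\uprho_U^{1/2}\tens\I)$ in an orthonormal basis, and put $Q_U=\sum_{i,j}\kb{b_{i,j}\Omega}$. This operator does not depend on the basis and is additive under direct sums. Furthermore
\[
\sum_{|w|=k}\kb{y_w\Omega}=\sum_{\alpha_1,\dotsc,\alpha_k}\frac{\mu(\alpha_1)\dotsm\mu(\alpha_k)}{d_{\alpha_1}\dotsm d_{\alpha_k}}\,Q_{U^{\alpha_1}\tens\dotsm\tens U^{\alpha_k}}.
\]
Decomposing the tensor products, we see that $D_n$ is a combination of the operators $d_\alpha^{-1}Q_{U^\alpha}$ with non-negative coefficients. These operators and $D_n$ have trace one, so $D_n=D_{\nu_n}$ for a probability measure $\nu_n$.

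Finally let $a$ be the real or the imaginary part of $z(s)$, so that $\|[a,D_n]\|_1\to0$, and let $u=\ee^{\ii ta}$. The Powers--St{\o}rmer inequality (\cite[Lemma 4.1]{PS}) gives
\[
\bigl\|[u,D_n^{1/2}]\bigr\|_{\HS}^2=\bigl\|(uD_nu^*)^{1/2}-D_n^{1/2}\bigr\|_{\HS}^2\leq\|uD_nu^*-D_n\|_1\leq|t|\,\bigl\|[a,D_n]\bigr\|_1\longrightarrow0.
\]
Now $a$ is the norm limit of $(\ee^{\ii ta}-\I)/(\ii t)$ as $t\to0$, and $\|[b,D_n^{1/2}]\|_{\HS}\leq2\|b\|$ for every bounded $b$. Hence $\|[a,D_n^{1/2}]\|_{\HS}\to0$.
\end{proof}

The next identity turns commutation with the density into invariance under translations.

\begin{lemma}\label{identity}
For any $b\in M^\sigma$ and any probability measure $\nu$ on $\Irr(\GG)$ we have
\[
\bigl\|\Delta(b)(\xi_\nu\tens\Omega)-\xi_\nu\tens b\Omega\bigr\|=\bigl\|[b,D_\nu^{1/2}]\bigr\|_{\HS}.
\]
\end{lemma}

\begin{proof}
The two vectors on the left have squared norm $\bh(b^*b)=\bh(bb^*)$. So do the Hilbert--Schmidt operators $bD_\nu^{1/2}$ and $D_\nu^{1/2}b$. It thus suffices to compare the mixed terms. Computing in the basis \eqref{onb} and using \eqref{eigen} we get
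\begin{equation}\label{mixed}
\Tr\bigl(D_\nu^{1/2}b^*D_\nu^{1/2}b\bigr)=\sum_{\alpha,\beta}\bigl(\nu(\alpha)\nu(\beta)\bigr)^{1/2}\sum_{i,j,k,l}(\uprho_{\alpha,i}\uprho_{\alpha,j}\uprho_{\beta,k}\uprho_{\beta,l})^{1/2}\,\bigl|\bh\bigl({U^\beta_{k,l}}^*b\,U^\alpha_{i,j}\bigr)\bigr|^2.
\end{equation}

On the other hand $\chi_\alpha\tens\I=\sum_{i,j}\Delta(U^\alpha_{i,j})(\I\tens{U^\alpha_{i,j}}^*)$, so that
\[
\Delta(b)(\chi_\alpha\tens\I)=\sum_{i,j}\Delta(b\,U^\alpha_{i,j})(\I\tens{U^\alpha_{i,j}}^*),\qquad
\chi_\beta\tens b=\sum_{k,l}\Delta(U^\beta_{k,l})(\I\tens{U^\beta_{k,l}}^*b).
\]
The invariance of $\bh$ and \eqref{kms} now give
\begin{align*}
\is{\chi_\beta\Omega\tens b\Omega}{\Delta(b)(\chi_\alpha\Omega\tens\Omega)}
&=\sum_{i,j,k,l}\bh\bigl({U^\beta_{k,l}}^*b\,U^\alpha_{i,j}\bigr)\,\bh\bigl(b^*U^\beta_{k,l}{U^\alpha_{i,j}}^*\bigr)\\
&=\sum_{i,j,k,l}\uprho_{\alpha,i}\uprho_{\alpha,j}\,\bigl|\bh\bigl({U^\beta_{k,l}}^*b\,U^\alpha_{i,j}\bigr)\bigr|^2.
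\end{align*}
Since $b\in M^\sigma$, a term of the last sum vanishes unless $\uprho_{\alpha,i}\uprho_{\alpha,j}=\uprho_{\beta,k}\uprho_{\beta,l}$. Consequently $\is{\xi_\nu\tens b\Omega}{\Delta(b)(\xi_\nu\tens\Omega)}$ is equal to \eqref{mixed}.
\end{proof}

Let $\theta$ be a weak${}^*$ cluster point of the states $\is{\xi_{\nu_n}}{\,\cdot\,\xi_{\nu_n}}$ on $\C(\GG)$, and let $(\pi,\sK,\xi)$ be its GNS triple. The scaling group preserves $\bh$ and fixes every $\chi_\alpha$, so it preserves $\theta$. Hence there is a strictly positive self-adjoint operator $B$ on $\sK$ such that
\[
B^{\ii t}\pi(a)\xi=\pi\bigl(\tau_t(a)\bigr)\xi,\qquad a\in\C(\GG),\;t\in\RR.
\]
We have $\sK=\bigoplus_{r\in\RR}\sK_r$, where $\sK_r=\ker(B-\ee^r)$ is the closed span of the vectors $\pi(U^\beta_{k,l})\xi$ with $\uprho_{\beta,k}/\uprho_{\beta,l}=\ee^r$. Define scalar functions $z^\alpha_{i,j}$ by the orthogonal expansion
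\[
z(s)\Omega=\sum_\alpha\sum_{i,j}z^\alpha_{i,j}(s)\,U^\alpha_{i,j}\Omega.
\]

\begin{theorem}\label{shift}
For all $\alpha\in\Irr(\GG)$, all indices $j,m$, all $s,r\in\RR$ and all $\eta\in\sK_r$ we have
\begin{equation}\label{shifteq}
\sum_iz^\alpha_{i,j}(s)\,\pi(U^\alpha_{i,m})\eta=z^\alpha_{m,j}(s+r)\,\eta.
\end{equation}
\end{theorem}

\begin{proof}
By the invariance of $\bh$, the formula
\[
W(\eta\tens a\Omega)=(\pi\tens\id)\bigl(\Delta(a)\bigr)(\eta\tens\Omega),\qquad\eta\in\sK,\;a\in\Pol(\GG)
\]
defines an isometry of $\sK\tens\Ltwo(\GG)$. It is unitary because $\Delta(\Pol(\GG))(\Pol(\GG)\tens\I)$ spans $\Pol(\GG)\tens\Pol(\GG)$. Thus $\Pi(a)=W(\I\tens a)W^*$ is a normal representation of $M$ which extends $(\pi\tens\id)\circ\Delta$. Its range commutes with $\I\tens M'$.

Let $z^\alpha(s)=\sum_{i,j}z^\alpha_{i,j}(s)U^\alpha_{i,j}$. By Proposition \ref{almost} and Lemma \ref{identity}, the vectors
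\[
\bigl(\Delta(z(s))-\I\tens z(s)\bigr)(\xi_{\nu_n}\tens\Omega)
\]
tend to zero. Projecting their second leg onto the span of the vectors $U^\alpha_{i,j}\Omega$ with a fixed $\alpha$ gives $c\,(\xi_{\nu_n}\tens\Omega)\to0$, where $c=\Delta(z^\alpha(s))-\I\tens z^\alpha(s)$ belongs to $\Pol(\GG)\tens\Pol(\GG)$. Hence $(\theta\tens\bh)(c^*c)=0$, which means that $W$ fixes $\xi\tens z^\alpha(s)\Omega$. Summing over $\alpha$ gives $\Pi(z(s))(\xi\tens\Omega)=\xi\tens z(s)\Omega$. As $\Omega$ is cyclic for $M'$, it follows that
\begin{equation}\label{onxi}
\Pi\bigl(z(s)\bigr)(\xi\tens\zeta)=\xi\tens z(s)\zeta,\qquad\zeta\in\Ltwo(\GG),\;s\in\RR.
\end{equation}

We now pass from $\xi$ to the other eigenvectors of $B$. Let $\eta=\pi(U^\beta_{k,l})\xi$ and $r=\log(\uprho_{\beta,k}/\uprho_{\beta,l})$. Unitarity of $U^\beta$ gives
\[
\eta\tens\zeta=\sum_p\Pi(U^\beta_{k,p})\bigl(\xi\tens{U^\beta_{l,p}}^*\zeta\bigr),\qquad\zeta\in\Ltwo(\GG).
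\]
The degrees of $U^\beta_{k,p}$ and ${U^\beta_{l,p}}^*$ add up to $r$ for every $p$. Using \eqref{central}, then \eqref{onxi} and then \eqref{central} again, we obtain
\begin{align*}
\Pi\bigl(z(s)\bigr)(\eta\tens\Omega)
&=\sum_p\Pi(U^\beta_{k,p})\Bigl(\xi\tens z\bigl(s+\log(\uprho_{\beta,k}\uprho_{\beta,p})\bigr){U^\beta_{l,p}}^*\Omega\Bigr)\\
&=\sum_p\Pi(U^\beta_{k,p})\bigl(\xi\tens{U^\beta_{l,p}}^*z(s+r)\Omega\bigr)=\eta\tens z(s+r)\Omega.
\end{align*}
By linearity and continuity this holds for all $\eta\in\sK_r$. The left hand side is
\[
W\bigl(\eta\tens z(s)\Omega\bigr)=\sum_\alpha\sum_{i,j,m}z^\alpha_{i,j}(s)\,\pi(U^\alpha_{i,m})\eta\tens U^\alpha_{m,j}\Omega,
\]
and comparing the coefficients of $U^\alpha_{m,j}\Omega$ yields \eqref{shifteq}.
\end{proof}

\section{$\Linf(\GG)$ is a factor}

We keep the representation $\pi$ and the spaces $\sK_r$ associated with a central family $z$. Let $\Lambda$ be the subgroup of $\RR$ generated by the numbers $r$ with $\sK_r\neq\{0\}$, regarded as a discrete group.

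\begin{proposition}\label{grouplike}
Assume that $\hh{\GG}$ has trivial amenable radical and let $z$ be a central family. Then there are a set $G_z$ of one-dimensional representations of $\GG$ and non-zero functions $f_g$ such that
\[
z(s)\Omega=\sum_{g\in G_z}f_g(s)\,g\Omega,\qquad s\in\RR.
\]
For each $g\in G_z$ there is a character $\kappa_g$ of $\Lambda$ such that $f_g(s+r)=\kappa_g(r)f_g(s)$ for $s\in\RR$ and $r\in\Lambda$. The characters $\kappa_g$ are pairwise distinct, and $\kappa_g$ is trivial only if $g=\I$.
\end{proposition}

\begin{proof}
Take $\alpha$ and $j$ such that the vector-valued function $v(s)=\bigl(\uprho_{\alpha,i}^{-1/2}z^\alpha_{i,j}(s)\bigr)_i$ is not identically zero, and let $\sH_0$ be the span of its values. The unitary $Y=\bigl((\id\tens\pi)\overline{U^\alpha}\bigr)^*$ has entries $Y_{m,i}=(\uprho_{\alpha,i}/\uprho_{\alpha,m})^{1/2}\pi(U^\alpha_{i,m})$. Thus \eqref{shifteq} reads
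\[
Y\bigl(v(s)\tens\eta\bigr)=v(s+r)\tens\eta,\qquad\eta\in\sK_r.
\]
Consequently, whenever $\sK_r\neq\{0\}$, the rule $v(s)\mapsto v(s+r)$ defines a unitary operator on the finite-dimensional space $\sH_0$. These unitaries commute, so they have a common unit eigenvector $v$. The operator $Y$ acts by a scalar on each $v\tens\sK_r$, and hence it maps $v\tens\sK$ onto itself. Therefore it commutes with $\kb{v}\tens\I$. By Lemma \ref{inner} so does the irreducible representation $\overline{U^\alpha}$, which must then be one-dimensional. This proves the first assertion.

For $g\in G_z$ equation \eqref{shifteq} says that $f_g(s)\pi(g)\eta=f_g(s+r)\eta$ for $\eta\in\sK_r$. As $f_g\neq0$, the unitary $\pi(g)$ acts on each non-zero $\sK_r$ by a scalar $\kappa_g(r)$, and $f_g(s+r)=\kappa_g(r)f_g(s)$ for all $s$. It follows that $f_g$ is an eigenfunction of all translations from $\Lambda$, and the eigenvalues extend $\kappa_g$ to a character of $\Lambda$. This character determines $\pi(g)$, so the remaining assertions follow from the last part of Lemma \ref{inner}.
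\end{proof}

\begin{theorem}\label{factor}
Let $\GG$ be a compact quantum group such that $\hh{\GG}$ has trivial amenable radical. Then $\Linf(\GG)$ is a factor.
\end{theorem}

\begin{proof}
Regard a central element $z$ of $\Linf(\GG)$ as a constant central family. The functions $f_g$ of Proposition \ref{grouplike} are then constant, so all the characters $\kappa_g$ are trivial. Hence $G_z\subset\{\I\}$ and $z\Omega\in\CC\Omega$. Since $\Omega$ is separating, $z$ is a scalar.
\end{proof}

\section{The type of $\Linf(\GG)$}

We will use the following facts about a factor $M$ with a faithful normal state (\cite{Connes,CT}, see also \cite[Chapter XII]{Takesaki}). The \emph{flow of weights} is the restriction of the dual action to the center of $M\rtimes_\sigma\RR$. Its kernel is the closed subgroup $\{r\in\RR:\ee^r\in S(M)\}$, and the Connes invariant $S(M)$ is contained in the spectrum of $\nabla$. The factor is of type $\mathrm{III}_1$ if this kernel is $\RR$. It is of type $\mathrm{III}_\lambda$ with $0<\lambda<1$ if the kernel is $(\log\lambda)\ZZ$.

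\begin{lemma}\label{period}
In the situation of Proposition \ref{grouplike}, for all $g\in G_z$, $\alpha\in\Irr(\GG)$, all indices $i,j$ and all $s\in\RR$ we have
\begin{equation}\label{single}
f_g(s)\,g\,U^\alpha_{i,j}=f_g\bigl(s+\log(\uprho_{\alpha,i}\uprho_{\alpha,j})\bigr)\,U^\alpha_{i,j}\,g.
\end{equation}
Moreover $z(s+2\log\uprho_{\alpha,i})=z(s)$.
\end{lemma}

\begin{proof}
Let $\mathfrak{m}$ be an invariant mean on the abelian group $\Lambda$. For $g\in G_z$ and $s\in\RR$ define $z_g(s)\in M$ by
\[
\varphi\bigl(z_g(s)\bigr)=\mathfrak{m}\Bigl(r\mapsto\overline{\kappa_g(r)}\,\varphi\bigl(z(s+r)\bigr)\Bigr),\qquad\varphi\in M_*.
\]
Every translate of $z$ satisfies \eqref{central}, so $z_g$ satisfies it too. The mean of a non-trivial character is zero and the characters $\kappa_{g'}$ are distinct. Taking $\varphi=\bh({U^\beta_{k,l}}^*\,\cdot\,)$ for all $\beta,k,l$ therefore shows that $z_g(s)=f_g(s)g$. This proves \eqref{single}.

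Equation \eqref{single} is an identity in $\Pol(\GG)$, so we may apply the counit to it. For $i=j$ this gives $f_g(s)=f_g(s+2\log\uprho_{\alpha,i})$ for every $g\in G_z$, and the second claim follows.
\end{proof}

\begin{theorem}\label{type}
Let $\GG$ be a non-trivial compact quantum group such that $\hh{\GG}$ has trivial amenable radical. Let $\Upsilon$ be the closed subgroup of $\left]0,+\infty\right[$ generated by the eigenvalues of all the operators $\uprho_\alpha$.
\begin{enumerate}
\item If $\Upsilon=\{1\}$, i.e.~$\GG$ is of Kac type, then $\Linf(\GG)$ is a factor of type $\mathrm{II}_1$.
\item If $\Upsilon=\left]0,+\infty\right[$ then $\Linf(\GG)$ is a factor of type $\mathrm{III}_1$.
\item If $\Upsilon=q^{\ZZ}$ with $0<q<1$ then $\Linf(\GG)$ is a factor of type $\mathrm{III}_q$ or $\mathrm{III}_{q^2}$. The type is $\mathrm{III}_{q^2}$ if and only if there is a one-dimensional representation $g$ of $\GG$, possibly trivial, such that
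\begin{equation}\label{sign}
g\,U^\alpha_{i,j}=(-1)^k\,U^\alpha_{i,j}\,g\qquad\text{whenever}\quad\uprho_{\alpha,i}\uprho_{\alpha,j}=q^k.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem \ref{factor} the algebra $M=\Linf(\GG)$ is a factor. In the first case $\bh$ is a trace. If $M$ were finite-dimensional, the counit would be a character of a matrix algebra and $\GG$ would be trivial. So $M$ is of type $\mathrm{II}_1$.

By Lemmas \ref{core} and \ref{period} the kernel of the flow of weights contains all the numbers $2\log\uprho_{\alpha,i}$. Being a closed subgroup, it contains $2\log\Upsilon$. This settles the second case.

In the third case the spectrum of $\nabla$ is contained in $q^{\ZZ}\cup\{0\}$, so the kernel is either $(\log q)\ZZ$ or $(2\log q)\ZZ$. Suppose it is the latter. By Lemma \ref{core} there is a central family $z'$ for which $\log q$ is not a period. Then $z(s)=z'(s)-z'(s+\log q)$ is a non-zero central family. By Lemma \ref{period} the family $z'$ has period $2\log q$, so $z(s+\log q)=-z(s)$. Any $g\in G_z$ thus satisfies $f_g(s+\log q)=-f_g(s)$, and \eqref{single} gives \eqref{sign}.

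Conversely, let $g$ satisfy \eqref{sign}. As $g$ has degree zero, the function $z(s)=\exp(\pi\ii s/\log q)\,g$ belongs to the core. It satisfies \eqref{central}, so it is central there. Translation by $\log q$ changes its sign, and hence the kernel is $(2\log q)\ZZ$.
\end{proof}

\begin{corollary}
If $\GG$ is a non-trivial compact quantum group and $\C(\GG)$ is simple then $\Linf(\GG)$ is a factor. It is of type $\mathrm{II}_1$ if $\GG$ is of Kac type, and of type $\mathrm{III}_\lambda$ with $\lambda\in\left]0,1\right]$ otherwise.
\end{corollary}

Some assumption on the radical is needed in both theorems. The algebra $\Linf(\operatorname{SU}_q(2))$ has a non-trivial center, and the quantum groups constructed in \cite{KW,factors} give factors of type $\mathrm{II}_\infty$ and $\mathrm{III}_0$. Theorems \ref{factor} and \ref{type} show that, for any compact quantum group, each of these three phenomena forces some representation of $\C(\GG)$ to factor through a proper closed quantum subgroup.

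\end{document}
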